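\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}

\newcommand{\M}{\mathcal{M}}
\newcommand{\Mb}{\overline{\mathcal{M}}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\R}{\mathbb{R}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dv}{div}

\begin{document}

\noindent\textbf{\Large Hot cosmologies have no pre-big bang\\ extensions as weak solutions}

\vspace{6mm}

\noindent\parbox{11cm}{\small A spacetime can be continued through a singularity with locally integrable Christoffel symbols only if a cloud of freely falling particles, of positive measure in phase space, reaches the singularity with bounded collision energies. We prove this with no symmetry, energy or causality condition. The extended metric may be discontinuous, unbounded or degenerate, so the result applies in particular to all weak solutions of the Einstein equations in the Geroch-Traschen class. For Robertson-Walker spacetimes with arbitrary behavior of the scale factor at the big bang, and for every $p\in[1,\infty]$, we determine exactly when the big bang can be crossed with Christoffel symbols in $L^p$. For a flat or closed universe of finite age it never can. We also rule out such a crossing for the Schwarzschild and Kasner singularities, and for stable big bangs and spatially compact inflationary cosmologies without symmetry.}
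\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\section{Introduction}

Whether anything precedes the big bang is a question that the singularity theorems leave open. Those theorems, and their inflationary counterpart \cite{BGV}, produce incomplete geodesics. They do not say that the spacetime cannot be enlarged. Divergence of the curvature does not settle the matter either, because the Einstein equations make sense for rough metrics. The curvature is a well defined distribution when the Christoffel symbols are locally square integrable \cite{GT,LM}, and sometimes when they are only integrable \cite{Garfinkle}. For this reason Christodoulou \cite{Chr} formulated cosmic censorship in terms of square integrable connections.\\

\noindent Klein and Reschke \cite{KR} extended inflationary Robertson-Walker cosmologies through a lightlike big bang to negative cosmological times. In two dimensions their metric is nondegenerate and $\mathcal C^1$. In four dimensions the angular part of the metric typically vanishes at the big bang, and the Christoffel symbols are then not integrable. It is natural to ask whether this is a defect of the construction, or whether no pre-big bang extension can carry the field equations.\\

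\noindent In this paper we answer that question by means of an obstruction that applies to every spacetime. Suppose that a spacetime $\M$ is an open subset of a manifold $\Mb$, that $\Mb\smallsetminus\M$ has positive measure, and that the Christoffel symbols of $\M$ are locally integrable in the charts of $\Mb$. We show that there is then a family of incomplete timelike geodesics, of positive Liouville measure, whose relative speeds stay uniformly below the speed of light wherever two of them meet (Theorem \ref{main}). We call such a family a cold cloud. A singularity that heats every cloud without bound therefore cannot be crossed.\\

\noindent The spatially flat universe with scale factor $a(t)$ shows how this happens. Two freely falling particles of unit mass have conserved comoving momenta $P$ and $P'$. If they meet at time $t$, their relative Lorentz factor is
\begin{equation}
\frac{\sqrt{a^2(t)+|P|^2}\,\sqrt{a^2(t)+|P'|^2}-P\cdot P'}{a^2(t)} .
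\end{equation}
For nonzero momenta this diverges as $a(t)\to0$, unless $P$ and $P'$ point in the same direction. In two spacetime dimensions half of all particles do move in the same direction, which is why the two dimensional extensions of \cite{KR} can exist. In four dimensions a cloud can remain cold only if its particles spread out so much that different directions no longer meet.\\

\noindent For Robertson-Walker spacetimes we obtain a complete classification (Theorem \ref{RW}). Let $R$ be the area radius of the past light cone of a comoving observer, regarded as a function of the affine parameter. The big bang can be crossed with Christoffel symbols in $L^p$ if and only if the curvature parameter is $0$ or $-1$, the affine parameter has finite range, and the derivative of $\log R$ is in $L^p$ near the big bang. Up to bounded factors, $R^2$ is the angular metric coefficient that degenerates in \cite{KR}. The degeneracy found there thus reflects an intrinsic obstruction.\\

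\noindent The idea that a singularity is impassable when it crushes every infalling body goes back to Ellis and Schmidt \cite{ES} and Tipler \cite{Tipler}; see also \cite{Ori}. Our criterion is a phase space version of that idea. The closest rigorous results are those of Sbierski, who excluded locally Lipschitz extensions of Robertson-Walker spacetimes with particle horizons \cite{SbHol} and of weak null singularities \cite{SbHol,SbWNS}, and of Cameron and Sbierski \cite{CS}, who treat spherically symmetric extensions of weak null singularities with Christoffel symbols in $L^p$.\\

\noindent A parallel line of work concerns continuous nondegenerate metrics. Extensions of that kind exist for Milne-like \cite{GL} and asymptotically de Sitter \cite{YQ,GLQ} cosmologies. They do not exist for the Schwarzschild \cite{SbSchw} or Kasner \cite{Miethke} spacetimes, for timelike complete spacetimes \cite{GLS,MS}, or for certain cosmologies without particle horizons \cite{SbFLRW,Ling}. Continuity of the metric and integrability of the connection are independent conditions. In the inextendibility results just cited, continuity is used to control the light cones near the boundary. We have no such control, and use Liouville's theorem in its place.\\

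\noindent Section \ref{defs} defines the extensions we consider. Section \ref{clouds} proves the general obstruction, and Section \ref{hot} turns it into a criterion for cosmologies without symmetry. Section \ref{3+1} contains the classification for Robertson-Walker spacetimes. Examples are given in Section \ref{examples}, and Section \ref{conclusions} discusses the scope of the results. The proof of one technical lemma is placed in the appendix, Section \ref{appendix}.

\section{Extensions with integrable connection}\label{defs}

\noindent Manifolds are smooth, connected, Hausdorff and second countable. A spacetime $(\M,g)$ has dimension $n\geq2$ and a time oriented Lorentzian metric of class $\mathcal C^2$. In a given chart we write $G$ for the matrix of $g$, $\Gamma$ for the array of its Christoffel symbols, and $|\cdot|$ for Euclidean norms.

\begin{definition}\label{ext}
Let $1\leq p\leq\infty$. An \emph{$L^p$ extension} of $(\M,g)$ is a manifold $\Mb$ that contains $\M$ as an open submanifold, such that $\Gamma\in L^p(Q\cap\M)$ for every chart of $\Mb$ and every compact subset $Q$ of its domain. The extension is \emph{essential} if there are a connected chart domain $U\subset\Mb$ and a component $\Omega$ of $U\cap\M$ such that $U\smallsetminus\Omega$ has positive Lebesgue measure.
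\end{definition}

\noindent Nothing is assumed about a metric outside $\M$, or about the regularity of $\partial\M$. Every $L^p$ extension is an $L^1$ extension. An extension in the Geroch-Traschen class, where $G,G^{-1}\in L^\infty_{\rm loc}$ and $\partial G\in L^2_{\rm loc}$, is an $L^2$ extension. The semi-regular metrics of \cite{Garfinkle} give $L^1$ extensions.

\begin{remark}\label{essential}
An extension is essential in each of the following cases.
\begin{enumerate}
\item[(a)] $\Mb\smallsetminus\M$ has positive measure, for example because it contains an open pre-big bang region. Indeed, in an inessential extension $\M$ has full measure in every connected chart domain that it meets. The closure of $\M$ is then open, so it is all of $\Mb$, and $\M$ has full measure.
\item[(b)] $\M$ is globally hyperbolic, $\Mb\neq\M$, and $g$ extends to a continuous nondegenerate metric on $\Mb$. By \cite[Lemma 2.17]{SbSchw} and \cite[Proposition 2.2]{SbProof} there is then a coordinate box that is divided by a Lipschitz graph contained in $\partial\M$, with one side lying in $\M$. Take $\Omega$ to be that side.
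\end{enumerate}
Example \ref{point} shows that inessential extensions cannot be excluded in our theorems.
\end{remark}

\noindent Let $\T\subset T\M$ be the open set of all timelike vectors, of any length and either time orientation. The geodesic flow $\Phi_s$ on $\T$ has generator $X$ and preserves the Liouville measure $\mu$, where
\begin{equation}
X=v^i\frac{\partial}{\partial x^i}-\Gamma^l_{ij}v^iv^j\frac{\partial}{\partial v^l},\qquad d\mu=|\det G|\,dx\,dv .
\end{equation}
The invariance of $\mu$ is equivalent to the identity
\begin{equation}\label{liouville}
|\det G|\,X\psi=\frac{\partial}{\partial x^i}\big(|\det G|\,v^i\psi\big)-\frac{\partial}{\partial v^l}\big(|\det G|\,\Gamma^l_{ij}v^iv^j\psi\big).
\end{equation}
For $z\in\T$, let $(-T_-(z),T_+(z))$ be the maximal interval on which $\Phi_s z$ is defined. Since $\nabla g=0$, in any chart we have
\begin{equation}\label{dG}
|\partial G|\leq C_n|G||\Gamma|,\qquad|\partial G^{-1}|\leq C_n|G^{-1}||\Gamma|.
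\end{equation}

\section{Cold clouds}\label{clouds}

\begin{definition}\label{cold}
A \emph{cloud} is a Borel set $A\subset\T$ with $\mu(A)>0$, such that every $z\in A$ has $T_+(z)<\infty$ and $\Phi_sz\in A$ for $0\leq s<T_+(z)$. The cloud is \emph{cold} if there is a constant $\Lambda$ such that
\begin{equation}\label{coldeq}
\Lambda^{-1}\leq|g(v,v')|\leq\Lambda
\end{equation}
for all $v,v'\in A$ with the same base point, including $v=v'$.
\end{definition}

\noindent The definition refers only to $(\M,g)$. It says that the masses and the collision energies of the particles stay bounded all the way to the singularity, and that the masses stay away from zero. Their energies relative to a given family of observers may diverge.\\

\noindent Fix an essential $L^1$ extension, with $U$ and $\Omega$ as in Definition \ref{ext}, and identify $U$ with an open subset of $\R^n$. Let $\mathcal L$ be the open set of Lorentzian $n\times n$ matrices, and let
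\begin{equation}
\mathcal O=\{(G,v)\in\mathcal L\times\R^n: G(v,v)<0\}.
\end{equation}
To each $\Psi\in \mathcal C_c^\infty(U\times\mathcal O)$ we associate the function on $\T$ given by
\begin{equation}\label{test}
\psi(x,v)=\begin{cases}\Psi(x,G(x),v)&\text{if }x\in\Omega,\\0&\text{otherwise.}\end{cases}
\end{equation}
For compact $Q\subset U$, the set $Q\cap\Omega$ is closed in $\M$. Therefore $\psi$ is $\mathcal C^1$ on $\T$. Its support need not be compact. However, $x$, $v$ and $G$ range over compact sets there, and $|X\psi|\leq C(1+|\Gamma|)$ by Eq.\eqref{dG}. Hence $\psi$ and $X\psi$ both belong to $L^1(\mu)$.

\begin{lemma}\label{nonzero}
For some choice of $\Psi$, $\int_\T X\psi\,d\mu\neq0$.
\end{lemma}

\begin{proof}
Suppose that all of these integrals vanish. Let $\varphi\in \mathcal C_c^\infty(U)$ and $\zeta\in \mathcal C_c^\infty(\mathcal L)$, and fix an index $j$. There is a function $\xi\in \mathcal C_c^\infty(\mathcal O)$ with
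\begin{equation}\label{moments}
|\det G|\int_{\R^n}\xi(G,v)\,v^i\,dv=\zeta(G)\,\delta^i_j\qquad\text{for all }G\in\mathcal L\text{ and all }i.
\end{equation}
To see this we may assume, using a partition of unity, that some ball in $\R^n$ consists of vectors that are timelike for every $G$ in a neighborhood of $\supp\zeta$. The coordinate functions $v^i$ are linearly independent on the ball, so there is a smooth $\xi_0(v)$, compactly supported in it, whose first moments are $\delta^i_j$. Take $\xi=\zeta(G)\xi_0(v)/|\det G|$.

Now let $\Psi=\varphi\,\xi$ and integrate Eq.\eqref{liouville}, first in $v$ and then in $x$. The result is
\begin{equation}\label{ibp}
\int_\Omega\partial_j\big[\varphi(x)\,\zeta(G(x))\big]\,dx=0 .
\end{equation}
Choose $\zeta_0\in \mathcal C_c^\infty(\R)$ with $\zeta_0(0)=1$, and apply Eq.\eqref{ibp} to
\begin{equation}
\zeta_m(G)=\zeta_0\Big(\frac1m\log\big(|G|+|G^{-1}|\big)\Big),
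\end{equation}
which has compact support in $\mathcal L$. As $m\to\infty$, $\zeta_m\to1$ boundedly, and $|\partial_j[\zeta_m(G(x))]|\leq C|\Gamma|/m$ by Eq.\eqref{dG}. Since $\Gamma$ is integrable on $\Omega\cap\supp\varphi$, we obtain $\int_\Omega\partial_j\varphi\,dx=0$.

This holds for all $\varphi$ and $j$, so the indicator function of $\Omega$ is almost everywhere constant on the connected set $U$. That is impossible, because $\Omega$ and $U\smallsetminus\Omega$ both have positive measure.
\end{proof}

\noindent The next lemma is a form of Green's formula for a measure preserving flow. It is in the spirit of the classical relation between almost everywhere completeness of a flow and skew-adjointness of its generator \cite{Nelson}.

\begin{lemma}\label{green}
Let $\psi\in \mathcal C^1(\T)$, with $\psi$ and $X\psi$ in $L^1(\mu)$. Suppose that, for each choice of sign,
\begin{equation}\label{dies}
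\liminf_{s\to T_\pm(z)}|\psi(\Phi_{\pm s}z)|=0\qquad\text{for almost every $z$ with }T_\pm(z)<\infty .
\end{equation}
Then $\int_\T X\psi\,d\mu=0$.
\end{lemma}

\begin{proof}
For $s>0$ let $D_s^\pm=\{T_\pm>s\}$. These sets increase to $\T$ as $s\to0$, and $\Phi_s(D_s^+)=D_s^-$. By the invariance of $\mu$,
\begin{equation}\label{shift}
\int_{D_s^-}\psi\,d\mu-\int_{D_s^+}\psi\,d\mu=\int_{D_s^+}(\psi\circ\Phi_s-\psi)\,d\mu=\int_0^s\!\int_{\Phi_\sigma(D_s^+)}X\psi\,d\mu\,d\sigma .
\end{equation}
For $0\leq\sigma\leq s$ the set $\Phi_\sigma(D_s^+)$ contains $D_s^+\cap D_s^-$. The right side of Eq.\eqref{shift} is therefore $s\int_\T X\psi\,d\mu+o(s)$.

It remains to show that the left side is $o(s)$. By Eq.\eqref{dies}, almost every $z\notin D_s^+$ satisfies
\begin{equation}
|\psi(z)|\leq\int_0^{T_+(z)}|X\psi|(\Phi_\sigma z)\,d\sigma .
\end{equation}
The map $\Phi_\sigma$ sends $\{\sigma<T_+\leq s\}$ injectively into $\T\smallsetminus D_s^+$. Integrating in $z$ thus gives
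\begin{equation}
\int_{\T\smallsetminus D_s^+}|\psi|\,d\mu\leq s\int_{\T\smallsetminus D_s^+}|X\psi|\,d\mu=o(s).
\end{equation}
The same estimate holds for $D_s^-$. So both integrals on the left side of Eq.\eqref{shift} equal $\int_\T\psi\,d\mu+o(s)$.
\end{proof}

\begin{theorem}\label{main}
A spacetime that has an essential $L^1$ extension contains a cold cloud.

More precisely, let $U$ and $\Omega$ be as in Definition \ref{ext}. There are a cold cloud $A$, a compact set $Q\subset U$ and a constant $C$ such that, in the chart on $U$, every $(x,v)\in A$ satisfies
\begin{equation}\label{bounds}
x\in Q\cap\Omega,\qquad|G(x)|+|G^{-1}(x)|+|v|\leq C,\qquad g(v,v)\leq-1/C .
\end{equation}
\end{theorem}

\begin{proof}
Take $\Psi$ from Lemma \ref{nonzero}. By Lemma \ref{green}, Eq.\eqref{dies} fails for one choice of sign. Replacing $\Psi(x,G,v)$ by $\Psi(x,G,-v)$ if necessary, we may assume that it fails for $T_+$. Let
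\begin{equation}
S=\{(x,v)\in\T: x\in\Omega,\ (x,G(x),v)\in\supp\Psi\}.
\end{equation}
There is then a set of positive measure of vectors $z$ such that $T_+(z)<\infty$ and $\Phi_sz\in S$ for all $s$ close to $T_+(z)$.

Let $A$ be the set of all $z$ with $T_+(z)<\infty$ whose whole forward orbit lies in $S$. Since $S$ is closed and $T_+$ is lower semicontinuous, $A$ is a Borel set, and it is forward invariant. The set of positive measure just found is covered by the sets $\Phi_s^{-1}(A)$ with $s>0$ rational. Hence $\mu(A)>0$.

Eq.\eqref{bounds} holds because $\supp\Psi$ is a compact subset of $U\times\mathcal O$. It gives the upper bound in Eq.\eqref{coldeq}. The lower bound follows from the reverse Cauchy-Schwarz inequality for timelike vectors.
\end{proof}

\begin{corollary}\label{complete}
If almost every timelike geodesic of $\M$ is complete, then $\M$ has no essential $L^1$ extension.
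\end{corollary}

\section{Hot big bangs without symmetry}\label{hot}

\noindent In this section $\M=(t_*,t^*)\times\Sigma$, where $t_*=-\infty$ is allowed, and
\begin{equation}\label{split}
g=-N^2dt^2+h_t .
\end{equation}
We assume that the slices $\Sigma_t$ are spacelike Cauchy surfaces. Let $\nu$ be their future unit normal, and let $K(Y,Z)=g(\nabla_Y\nu,Z)$ be their second fundamental form. The energy of a timelike vector $v$ is $E=|g(v,\nu)|$.

\begin{definition}
The big bang of $\M$ is \emph{hot} if there is no cold cloud of past directed vectors.
\end{definition}

\begin{remark}\label{use}
Suppose that the big bang is hot. By Theorem \ref{main}, there is no essential $L^1$ extension in which $\Omega$ lies to the past of some slice, because a future inextendible geodesic cannot remain in such a set. If in addition $\M$ is future timelike complete, or its future singularity is hot in the time reversed sense, there is no essential $L^1$ extension at all.
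\end{remark}

\begin{lemma}\label{flux}
Let $A$ be a cold cloud of past directed vectors, and let $A_0\subset A$ be compact with $\mu(A_0)>0$. For $t<\min_{A_0}t$, let $V(t)$ be the $h_t$-volume of the subset of $\Sigma_t$ met by the geodesics issuing from $A_0$, and let $E(t)$ be their largest energy there. Then there is a constant $c>0$ with $E(t)V(t)\geq c$ for all such $t$.
\end{lemma}

\begin{proof}
Let $A_t\subset A$ be the compact set of tangent vectors of these geodesics at $\Sigma_t$. The flux of $\mu$ through $A_t$ is
\begin{equation}
\mathcal F=\int_{\Sigma_t}\int_{A_t\cap T_x\M}E\;d\vol_{T_x\M}\,d\vol_{h_t}.
\end{equation}
By Liouville's theorem $\mathcal F$ does not depend on $t$. It is positive because the orbits through $A_t$ cover $A_0$.

Suppose $v\in A\cap T_x\M$. By Eq.\eqref{coldeq}, every $v'\in A\cap T_x\M$ is timelike with time component at most $\Lambda^{3/2}$ in absolute value in the rest frame of $v$. So the volume of $A\cap T_x\M$ is bounded by a constant $C$ independent of $x$. Hence $\mathcal F\leq CE(t)V(t)$.
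\end{proof}

\noindent Let $K_+$ denote the largest eigenvalue of $K$, or zero if that is negative. For a compact set $Q\subset\M$ and $t$ less than the times on $Q$, define
\begin{equation}
V_Q(t)=\vol_{h_t}\big(J^-(Q)\cap\Sigma_t\big),\qquad\kappa_Q(t)=\max_{J^-(Q)\cap\Sigma_t}\big(NK_++|dN|_{h_t}\big).
\end{equation}

\begin{theorem}\label{criterion}
Suppose that for every compact $Q\subset\M$,
\begin{equation}\label{crit}
\liminf_{t\to t_*}\;V_Q(t)\exp\int_t^{t_1}\kappa_Q(t')\,dt'=0,
\end{equation}
where $t_1<\min_Qt$ is fixed. Then the big bang is hot.
\end{theorem}

\begin{proof}
Write the future directed tangent of a timelike geodesic as $E(\nu+Y)$, with $Y$ tangent to the slices and $|Y|<1$. Since $\nabla_\nu\nu$ is the spatial gradient of $\log N$, and $dt/ds=E/N$, the geodesic equation gives
\begin{equation}
\frac{d\log E}{dt}=-NK(Y,Y)-dN(Y).
\end{equation}
Suppose there is a cold cloud of past directed vectors. Choose $A_0$ as in Lemma \ref{flux}, and let $Q$ be its projection to $\M$. Then $V(t)\leq V_Q(t)$ and $E(t)\leq E(t_1)\exp\int_t^{t_1}\kappa_Q$. So Eq.\eqref{crit} contradicts Lemma \ref{flux}.
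\end{proof}

\noindent The criterion involves no curvature. One consequence is that, for spatially compact models with moderate anisotropy, the incompleteness of past eternal inflation \cite{BGV} cannot be repaired by an extension.

\begin{corollary}\label{pinched}
Let $\Sigma$ be compact and $N=1$. Suppose that for $t\leq t_1$ all eigenvalues of $K$ lie between $H(t)$ and $cH(t)$, where $H\geq0$, $\int_{t_*}^{t_1}H\,dt=\infty$, and $c<n-1$. Then the big bang is hot.
\end{corollary}

\begin{proof}
The volume of $\Sigma_t$ is at most $C\exp\big(-(n-1)\int_t^{t_1}H\big)$, and $\kappa_Q\leq cH$.
\end{proof}

\section{Robertson-Walker spacetimes in $3+1$ dimensions}\label{3+1}

\noindent Let $\M=(t_*,\infty)\times\Sigma$, where $\Sigma$ is the simply connected three dimensional space of constant curvature $k\in\{1,0,-1\}$, and
\begin{equation}\label{frw}
g=-dt^2+a^2(t)\big[d\chi^2+S_k^2(\chi)\,d\theta^2\big].
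\end{equation}
Here $d\theta^2$ is the metric of the unit sphere $S^2$, and $S_k(\chi)$ is $\sin\chi$, $\chi$ or $\sinh\chi$ respectively. We take $-\infty\leq t_*<1$ and assume only that $a$ is positive and $\mathcal C^2$, that $a(t)\to0$ as $t\to t_*$, and that $a$ is bounded away from zero for large $t$. The last condition makes $\M$ future timelike complete. For $t<1$ define
\begin{equation}\label{defR}
u(t)=\int_{t_*}^ta\,dt',\qquad\eta(t)=\int_t^1\frac{dt'}{a},\qquad R(t)=a(t)\,S_k(\eta(t)).
\end{equation}
When it is finite, $u$ is an affine parameter along null geodesics that vanishes at the big bang. For $k\neq1$, $R$ is the area radius of the past light cone of a point at time $t=1$.

\begin{theorem}\label{RW}
For $1\leq p\leq\infty$ the following are equivalent.
\begin{enumerate}
\item[(a)] $\M$ has an essential $L^p$ extension.
\item[(b)] $k\neq1$, $u$ is finite, and $\beta=d\log R/du$ belongs to $L^p((0,u_1),du)$ for some $u_1>0$.
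\item[(c)] $\M$ has an extension with a continuous nondegenerate metric of class $W^{1,p}_{\rm loc}$, in which a null hypersurface separates $\M$ from an open pre-big bang region.
\end{enumerate}
\end{theorem}

\noindent We use the null coordinate $w=\chi-\eta$; coordinates of this type underlie the extensions in \cite{GL,YQ,GLQ}. Let $k\neq1$ and let $u$ be finite. Put $C_k=S_k'$ and $q=C_k(\eta)/S_k(\eta)$. The addition formula for $S_k$ turns Eq.\eqref{frw} into
\begin{equation}\label{null}
g=-2\,du\,dw+a^2dw^2+r^2d\theta^2,\qquad r=R\,\big(C_k(w)+q\,S_k(w)\big).
\end{equation}
Since $d\eta/du=-1/a^2$ and $C_k^2+kS_k^2=1$,
\begin{equation}\label{ids}
\frac{dq}{du}=\frac1{R^2},\qquad\frac{d(a^2)}{du}=2\dot a,\qquad\dot a=q+a^2\beta .
\end{equation}

\noindent A timelike geodesic has conserved mass $m=\sqrt{-g(v,v)}$ and conserved comoving momentum of magnitude $P$. It projects to a geodesic of $\Sigma$. If $s$ is its parameter and $\ell$ is the comoving distance that it travels, then
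\begin{equation}\label{geod}
\left|\frac{dt}{ds}\right|=E=\frac{\sqrt{P^2+m^2a^2}}{a},\qquad\left|\frac{d\ell}{dt}\right|=\frac{P}{a\sqrt{P^2+m^2a^2}} .
\end{equation}
For $P>0$ it follows that
\begin{equation}\label{lag}
0\leq\frac1a-\left|\frac{d\ell}{dt}\right|\leq\frac{m^2a}{2P^2}.
\end{equation}

\begin{lemma}\label{lower}
If $\M$ contains a cold cloud, then $k\neq1$, $u$ is finite, and $\liminf_{t\to t_*}R>0$. In particular $\eta\to\infty$ and $q\to\sqrt{-k}$ as $t\to t_*$.
\end{lemma}

\begin{proof}
The cloud is past directed, by future completeness. The vectors with $P=0$ form a null set, so we may choose $A_0$ in Lemma \ref{flux} with $P>0$ on $A_0$. These geodesics are incomplete, so $u$ is finite by Eq.\eqref{geod}. Also $E(t)\leq C/a$.

If $k=1$ then $V(t)\leq Ca^3$. So $E(t)V(t)\to0$, contrary to Lemma \ref{flux}.

If $k\neq1$, geodesics of $\Sigma$ are minimizing. By Eq.\eqref{lag} and the finiteness of $u$, the geodesics issuing from $A_0$ meet $\Sigma_t$ within a shell $|\chi-\eta(t)|\leq C$. Therefore $V(t)\leq Ca^3(1+S_k^2(\eta))$, and Lemma \ref{flux} gives $a^2+R^2\geq c>0$. The claims follow because $a\to0$.
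\end{proof}

\noindent The next lemma says that the expansion of the symmetry spheres is no more singular than the Christoffel symbols of any essential extension. It is proved in Section \ref{appendix}.

\begin{lemma}\label{expansion}
If $\M$ has an essential $L^p$ extension, then $\beta\in L^p((0,u_1),du)$ for some $u_1>0$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{RW}]
Clearly (c) implies (a). By Theorem \ref{main} and Lemmas \ref{lower} and \ref{expansion}, (a) implies (b).

Assume (b). Then $R$ has a finite positive limit $R_0$ at $u=0$. Consequently $\eta\to\infty$ and $q\to\sqrt{-k}$. By Eq.\eqref{ids}, the functions $R$, $q$ and $a^2$ belong to $W^{1,p}(0,u_1)$. For small $u_1$, Eq.\eqref{null} holds on $\{0<u<u_1,\ |w|<1\}\times S^2$, and $r\to R_0e^{\sqrt{-k}\,w}>0$ as $u\to0$.

Attach the set $\{u\leq0,\ |w|<1\}\times S^2$, and give the metric coefficients there their limiting values at $u=0$. The resulting manifold is Hausdorff, since $u$ is continuous on it and positive on $\M$. Its metric is continuous, nondegenerate and of class $W^{1,p}_{\rm loc}$. The hypersurface $u=0$ is null because $g^{uu}=-a^2$ vanishes there. This is (c).
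\end{proof}

\begin{corollary}\label{finiteage}
Let the big bang occur at the finite time $t_*=0$.
\begin{enumerate}
\item[(a)] If $k=0$ or $k=1$, then $\M$ has no essential $L^1$ extension, whatever the scale factor.
\item[(b)] If $k=-1$, then $\M$ has an essential $L^p$ extension if and only if $(\dot a-1)/a^2\in L^p((0,1),a\,dt)$.
\end{enumerate}
\end{corollary}

\begin{proof}
(a) Only $k=0$ needs comment. In that case $d\log\eta/dt=-1/R$. If $R$ were bounded away from zero near $t=0$, then $\eta$ would stay bounded, contrary to Lemma \ref{lower}.

(b) We have $(\dot a-1)/a^2=d\log(ae^\eta)/du$, and this differs from $\beta$ by $1/(Rae^\eta)$. If either derivative is integrable, then $\eta\to\infty$, and both $R$ and $ae^\eta$ have finite positive limits. The difference is then bounded.
\end{proof}

\section{Examples}\label{examples}

\begin{example}
Corollary \ref{finiteage}(a) applies to the flat dust, radiation and $\Lambda$CDM universes, to flat power law inflation, and to every flat model considered in \cite{KR}. None of them has a pre-big bang region in any $L^1$ extension. By Remark \ref{essential}(b), none has a proper extension with continuous nondegenerate metric of class $W^{1,1}_{\rm loc}$.

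The exponent $1$ is optimal. For $a(t)=t^\alpha$ the Christoffel symbols in Cartesian comoving coordinates are $O(1/t)$. In the obvious extension to $t\leq0$ they belong to weak $L^1$, and to $L^p_{\rm loc}$ for every $p<1$.
\end{example}

\begin{example}
Let $k=-1$ and $a(t)=t+t^{1+\epsilon}$ with $0<\epsilon<2$. These Milne-like spacetimes all have unbounded scalar curvature, and all have continuous extensions \cite{GL}. Since $(\dot a-1)/a^2\sim(1+\epsilon)t^{\epsilon-2}$, an essential $L^p$ extension exists exactly when $p(2-\epsilon)<2$. Thus the big bang can be crossed with square integrable connection if and only if $\epsilon>1$.
\end{example}

\begin{example}\label{hilltop}
Let $k=0$ and $t_*=-\infty$. Suppose that the Hubble parameter satisfies $H=H_0-c\,a^\gamma(1+o(1))$ as $a\to0$, with $H_0>0$, $c\neq0$ and $0<\gamma<1$. Then $a\sim H_0u$. From $d\eta=-da/(a^2H)$ we find
\begin{equation}
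\frac1R=H_0-\frac{c\,a^\gamma}{1-\gamma}(1+o(1)),\qquad\beta=\frac{H-1/R}{a}\sim\frac{c\gamma}{1-\gamma}\,a^{\gamma-1}.
\end{equation}
An essential $L^p$ extension therefore exists exactly when $p(1-\gamma)<1$.

This behavior occurs when an inflaton leaves a nondegenerate maximum of its potential in the infinite past, and slow roll means that $\gamma$ is small. Such a model has a continuous extension \cite{GLQ}. For $\gamma\leq1/2$ it has no essential extension with square integrable connection.
\end{example}

\begin{example}\label{point}
Let $k=1$ and $a(t)=ct$. Identify $\M$ with $\R^4\smallsetminus\{0\}$ in such a way that $t=|x|$. The metric coefficients are homogeneous of degree zero, so $G$ and $G^{-1}$ are bounded and $|\Gamma|\leq C/|x|$. Hence $\R^4$ is an $L^p$ extension for every $p<4$, and it lies in the Geroch-Traschen class. The big bang is filled in by a single point, with nothing behind it. So the word ``essential'' cannot be dropped from Theorems \ref{main} and \ref{RW}.
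\end{example}

\begin{example}
Consider a Kasner spacetime on $(0,\infty)\times\R^3$ whose largest exponent $p_{\max}$ is less than $1$. Particle horizons are finite, so $V_Q\leq Ct$, while $\kappa_Q=p_{\max}/t$. The big bang is hot by Theorem \ref{criterion}. For the flat Kasner spacetime, with $p_{\max}=1$, an extension exists.

In the interior of the Schwarzschild spacetime use the slices of constant area radius $r$, reversing time in the black hole. Then $V_Q\leq Cr^{3/2}$ and $\exp\int\kappa_Q\leq C/r$ near $r=0$. Every incomplete timelike geodesic of the maximal analytic extension ends at $r=0$. That spacetime therefore has no essential $L^1$ extension.

The same conclusion holds for the maximal analytic extension of a rotating subextremal Kerr black hole, by Corollary \ref{complete}. Its incomplete timelike geodesics have vanishing Carter constant \cite{Carter}, so they form a null set.
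\end{example}

\begin{example}
Let $\Sigma$ be compact. Suppose that, for some constants $\sigma>0$ and $0<b<1$,
\begin{equation}\label{stable}
\tr K=\frac1t,\qquad K_+\leq\frac bt,\qquad N=1+O(t^\sigma),\qquad|dN|_{h_t}=O(t^{-b})
\end{equation}
as $t\to0$. Then $V_Q\leq Ct$ and $\exp\int\kappa_Q\leq Ct^{-b}$, so the big bang is hot.

Fournodavlos, Rodnianski and Speck \cite{FRS} proved estimates that include Eq.\eqref{stable} for all sufficiently small perturbations of the subcritical Kasner solutions of the Einstein-scalar field equations on a torus. These include the flat Robertson-Walker solution. We thus obtain open sets of initial data, without symmetry, whose big bangs cannot be crossed in the sense of Remark \ref{use}.
\end{example}

\section{Conclusions}\label{conclusions}

\noindent If a spacetime is continued through a singularity with integrable connection, then a positive measure of freely falling particles must arrive there without being heated indefinitely. This condition is intrinsic to the original spacetime. It can be tested with the volume and the second fundamental form of a foliation, without any information on curvature.\\

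\noindent For Robertson-Walker cosmologies the answer is complete. A big bang can be crossed with connection in $L^p$ only when the area radius of past light cones has a finite positive limit, and then only if its derivative is in $L^p$. In those cases the lightlike extension of Eq.\eqref{null} already has the best possible integrability, and discontinuous, degenerate or asymmetric extensions gain nothing. In all other cases, which include every flat or closed universe of finite age, there is no pre-big bang region in such an extension.\\

\noindent The results have three limitations. They do not address continuous metrics whose connection is not integrable. They do not address reformulations of the field equations, such as that of \cite{Stoica}, which are designed to tolerate a non-integrable connection at a degenerate metric. Finally, the existence part of Theorem \ref{RW} concerns regularity only, and makes no claim that a given matter model is satisfied beyond the big bang.

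\section{Appendix}\label{appendix}

\textbf{Proof of Lemma \ref{expansion}}

\begin{proof}
Let $U$, $\Omega$, $Q$ and the cloud $A$ be as in Theorem \ref{main}. By Lemma \ref{lower}, $k\neq1$ and $u$ is finite. Moreover, near $u=0$ the function $R$ is bounded away from zero, $q$ and $dq/du$ are bounded, and $q\to\sqrt{-k}$. Constants below do not depend on $u$.\\

\noindent\emph{Step 1. A radial part of the cloud.} A past directed timelike vector with $P>0$ is specified by its time $t_1$, its position $y\in\Sigma$, the numbers $m$ and $P$, and a direction $\theta\in S^2$. By Fubini's theorem we can fix $y$, $m$ and $P>0$ so that the pairs $(t_1,\theta)$ that give vectors of $A$ contain a compact set of positive measure.

Place the origin $\chi=0$ at $y$. The corresponding geodesics are radial. By Eq.\eqref{geod}, at time $t<t_1$ such a geodesic has angular position $\theta$ and
\begin{equation}
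w=\int_1^{t_1}\frac{P\,dt'}{a\sqrt{P^2+m^2a^2}}-\int_t^1\Big(\frac1a-\frac{P}{a\sqrt{P^2+m^2a^2}}\Big)dt' .
\end{equation}
The first term is a function of $t_1$ with positive derivative. The second does not depend on $t_1$, and it converges as $t\to t_*$ by Eq.\eqref{lag}. Consequently there is a compact set $B\subset\R\times S^2$ of positive measure with the following property. For all small $u$, these geodesics pass through every point $(u,w,\theta)$ with $(w,\theta)\in B_u$, where $B_u$ is a translate of $B$ in $w$ by an amount that tends to zero with $u$. We call these points \emph{good}.

At a good point the tangent vector $v\in A$ has components
\begin{equation}\label{comp}
\frac{du}{ds}=-\sqrt{P^2+m^2a^2},\qquad\frac{dw}{ds}=-\frac{m^2}{P+\sqrt{P^2+m^2a^2}},\qquad\frac{d\theta}{ds}=0,
\end{equation}
which are bounded.\\

\noindent\emph{Step 2. Two Riemannian metrics.} Choose $w_1$ with $B\subset\{|w|<w_1-1\}$, and let $\W=\{0<u<u_1,\ |w|<w_1\}\times S^2\subset\M$. For small $u_1$, the factor $C_k(w)+qS_k(w)$ in Eq.\eqref{null} lies between positive constants on $\W$, so $r\geq c>0$. On $\W$ define
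\begin{equation}
e=du^2+dw^2+r^2d\theta^2 .
\end{equation}
Both $g$ and $g^{-1}$ are bounded with respect to $e$. By Eqs.\eqref{null} and \eqref{ids},
\begin{equation}\label{dr}
|d\log r-\beta\,du|_e\leq C,\qquad|\dot a|\leq C+a^2|\beta| .
\end{equation}

Let $\nabla$ be the connection of $g$. Direct calculation from Eq.\eqref{frw} gives
\begin{equation}\label{hess}
\nabla du=-\dot a\,g .
\end{equation}
The components of $\nabla dw$ in the $(u,w)$ plane are $O(|\dot a|)$, its mixed components vanish, and its angular part is $g^{-1}(d\log r,dw)\,r^2d\theta^2$. Since $e=g+2\,du\,dw+du^2+(1-a^2)dw^2$, it follows that
\begin{equation}\label{nablae}
|\nabla e|_e\leq C(1+|\beta|).
\end{equation}

Let $\delta$ be the Euclidean metric of the chart on $U$. On $\Omega$ we have $|\nabla\delta|_\delta\leq C|\Gamma|$. The function
\begin{equation}
\Delta=\tr_e\delta+\tr_\delta e
\end{equation}
on $\Omega\cap\W$ measures the distortion between the two metrics. We claim that $\Delta$ is bounded by a constant $\Delta_0$ at good points. To see this, consider the Riemannian metric $g+2m^{-2}v^\flat\otimes v^\flat$, whose inverse is $g^{-1}+2m^{-2}v\otimes v$. Both tensors are bounded with respect to $\delta$ by Eq.\eqref{bounds}, and with respect to $e$ by Eq.\eqref{comp}. This proves the claim.

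Choose $\varphi\in \mathcal C_c^\infty(U)$ equal to $1$ near $Q$. Choose a smooth function $\zeta$ equal to $1$ on $(-\infty,\Delta_0+1]$ and to $0$ on $[\Delta_0+2,\infty)$. Let both take values in $[0,1]$. Define $f=\varphi\,\zeta(\Delta)$ on $\Omega\cap\W$ and $f=0$ on the rest of $\W$. Then $f$ is $\mathcal C^1$, and at good points $f=1$ and $df=0$. On $\supp f$ the metrics $e$ and $\delta$ are uniformly equivalent, and Eq.\eqref{nablae} gives
\begin{equation}\label{df}
|df|_e\leq C(1+|\Gamma|+|\beta|).
\end{equation}

Finally, let $Y=\delta^{-1}(du,\cdot)/|du|_\delta^2$, so that $du(Y)=1$. Since $|du|_e=1$, Eqs.\eqref{dr} and \eqref{hess} show that on $\supp f$,
\begin{equation}\label{Y}
|Y|_e\leq C,\qquad|\nabla Y|_e\leq C(1+|\Gamma|+a^2|\beta|),\qquad|Y(\log r)-\beta|\leq C .
\end{equation}

\noindent\emph{Step 3. First variation of the symmetry spheres.} Let $S$ be a sphere of constant $u$ and $w$, and let $Z$ be a $\mathcal C^1$ vector field along it. The tangential part $Z^\top$ has divergence with integral zero, and the normal part has tangential divergence $2Z(\log r)$. Thus
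\begin{equation}\label{firstvar}
2\int_SZ(\log r)\,d\theta=\int_S\dv_SZ\,d\theta ,
\end{equation}
where $d\theta$ is the area element of the unit sphere.

Let $\omega(w,\theta)\geq0$ be smooth and compactly supported in $|w|<w_1$, with $\int\omega\,dw\,d\theta=1$. Take $Z=\omega fY$, so that
\begin{equation}
\dv_SZ=\omega f\dv_SY+f\,Y^\top(\omega)+\omega\,Y^\top(f).
\end{equation}
Define
\begin{equation}
I(u)=\int_{\supp f}|\Gamma|\,dw\,d\theta,\qquad\varepsilon(u)=\int_{B_u^{\,c}}\omega\,dw\,d\theta,
\end{equation}
with both integrals taken at fixed $u$. Integrate Eq.\eqref{firstvar} over $w$. We use Eqs.\eqref{df} and \eqref{Y}, the bound $r\geq c$, and the facts that $f=1$ and $df=0$ on $B_u$. Since $\beta$ depends only on $u$, the result is
\begin{equation}\label{absorb}
(1-\varepsilon(u))\,|\beta(u)|\leq C_\omega\big(1+I(u)\big)+C_0\big(a^2+\varepsilon(u)\big)|\beta(u)| .
\end{equation}
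Here $C_\omega$ depends on $\omega$, but $C_0$ does not.

Concentrate $\omega$ near a Lebesgue density point of $B$, so that its integral over the complement of $B$ is less than $1/(4+4C_0)$. The same bound then holds for $\varepsilon(u)$ when $u$ is small, because $B_u$ is a small translate of $B$. Since also $a\to0$, the last term of Eq.\eqref{absorb} can be absorbed on the left. After decreasing $u_1$, we have
\begin{equation}\label{final}
|\beta(u)|\leq C\big(1+I(u)\big)\qquad\text{for }0<u<u_1 .
\end{equation}

On $\supp f$, the Lebesgue measure of the chart is comparable to $r^2du\,dw\,d\theta$, and $r\geq c$. For $p<\infty$, H\"older's inequality therefore gives
\begin{equation}
\int_0^{u_1}I(u)^p\,du\leq C\int_{\Omega\cap\supp\varphi}|\Gamma|^p\,dx<\infty .
\end{equation}
For $p=\infty$, $I$ is bounded. In both cases the lemma follows from Eq.\eqref{final}.
\end{proof}

\end{document}
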